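\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\md}{\mathfrak{d}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\mh}{\mathfrak{h}}
\newcommand{\mi}{\mathfrak{i}}
\newcommand{\mk}{\mathfrak{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\mn}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\pa}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\IO}{\mathrm{IO}}
\DeclareMathOperator{\Aut}{Aut}
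\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\jac}{jac}

\title{When is the Torelli group of a free group $1$-formal?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\IA_n$ be the group of automorphisms of the free group of rank $n$ which act trivially on its abelianization. We prove that $\IA_n$ is $1$-formal for every $n\ge 12$: its Malcev Lie algebra is the completion of an explicit Lie algebra with finitely many generators and quadratic relations. The corresponding group of outer automorphisms is $1$-formal as well. This is the counterpart, for free groups, of Hain's theorem on Torelli groups of surfaces. The isomorphism is built over $\bbQ$, one degree at a time, from finite dimensional linear systems. We deduce the solvability of these systems from the Kashiwara--Vergne theorem, although no solution of the Kashiwara--Vergne equations enters the recursion.
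\end{abstract}

\section{Introduction}

A finitely generated group $G$ is \emph{$1$-formal} if its Malcev Lie algebra is isomorphic to the degree completion of a graded Lie algebra with generators in degree $1$ and relations in degree $2$. The Malcev completion of such a group is determined by the cup product on $H^1(G;\bbQ)$; see the survey \cite{Suciu}. R.~Hain \cite{Hain} proved that the Torelli group of a closed surface of genus at least $6$ is $1$-formal. His proof rests on the Hodge theory of moduli spaces of curves.

The analogue of the Torelli group for the free group $F_n$ is
$$
\IA_n:=\ker\big(\Aut(F_n)\to \GL_n(\mathbb Z)\big),
$$
and no Hodge theory is known for it. A.~Pettet \cite{Pettet} found the quadratic relations in its Malcev Lie algebra. To the best of our knowledge, it has remained open whether there are further relations, and even whether this Lie algebra is graded.

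We settle both questions for $n\ge12$. For an explicit quadratic Lie algebra $\mh$, we construct a homomorphism
\begin{equation}\label{desired}
\rho:\Aut(F_n)\longrightarrow \GL_n(\bbQ)\ltimes\exp(\wh\mh)
\end{equation}
whose restriction to $\IA_n$ is the Malcev completion. The ranks $3\le n\le 11$ are not covered by our argument.

The construction starts from the action of $\Aut(F_n)$ on the completed free Lie algebra. This action preserves a noncommutative version of the Haar measure. We show that, in three or more variables, a change of coordinates turns this measure into the flat one. In the new coordinates, each generator of $\Aut(F_n)$ has a preferred lift to the right hand side of \eqref{desired}, and these lifts satisfy the relations of $\Aut(F_n)$.

The earlier results closest to ours are the following. The subgroup of basis-conjugating automorphisms is $1$-formal by a theorem of B.~Berceanu and S.~Papadima \cite{BP}. The image of the lower central series of $\IA_n$ under the Johnson homomorphisms was described by T.~Satoh \cite{Satoh} and J.~Darn\'e \cite{Darne}, and the stable cohomology of $\IA_n$ was studied by M.~Katada \cite{Katada} and E.~Lindell \cite{Lindell}. In these four papers $n$ is large compared with the degree under consideration, whereas $1$-formality concerns all degrees for a single $n$.

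Section \ref{sec:prelim} fixes notation and lists the facts about $\Aut(F_n)$ that we quote. In Section \ref{sec:constr} we define sprouts, which are approximations to the change of coordinates. We then state the main result (Theorem \ref{thm:main}) and reduce it to Lemmas \ref{lem:Haar} and \ref{lem:local}. These are proved in Sections \ref{sec:Haar} and \ref{sec:local}. Appendix \ref{app:outer} treats outer automorphisms.

The method of sprouts comes from the paper \cite{DS} by V.~Dolgushev and G.~Schneider, who trace it to Proposition 5.8 in V.~Drinfeld's paper \cite{Drinfeld}. One takes a genuine solution, whose existence is known for indirect reasons, and corrects it by exponentials of derivations until it matches a given approximation. This shows that the next linear system is solvable. We use this argument to descend from $\bbR$ to $\bbQ$, as in \cite{DS}, and also to pass from generic values of a parameter to a special one. Claims \ref{cl:merge} and \ref{cl:handle} are versions of the gluing and elliptic constructions of A.~Alekseev, N.~Kawazumi, Y.~Kuno and F.~Naef \cite{AKKN}; we prove them in the form we need.

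\subsection{Preliminaries}\label{sec:prelim}

The ground field $\bbK$ is $\bbQ$ unless we say that it is $\bbR$. Let $H$ be the vector space with basis $y_1,\dots,y_n$, let $L=\bigoplus_{k\geq 1} L_k$ be the free Lie algebra on $H$, and let $A=U(L)$ be the tensor algebra, with augmentation $\epsilon$. A hat denotes completion with respect to the degree, and maps between completed objects are continuous. We write $u\cdot v$ for the adjoint action of $u\in\wh A$ on $v\in\wh L$.

The derivations of $L$ form the graded Lie algebra
$$
\md=\bigoplus_{k\ge0}\md_k,\qquad \md_k=\Hom(H,L_{k+1}).
$$
We denote by $E_i(w)$ the derivation which sends $y_i$ to $w$ and kills the other generators. The group $\Aut(\wh L)$ is the semidirect product of $\GL(H)$ and $\cU:=\exp(\wh\md_{\ge1})$.

For $I\subset[n]:=\{1,\dots,n\}$, the symbols $H_I$, $L_I$, $A_I$, $\cU_I$ refer to the variables $y_i$ with $i\in I$. Automorphisms (resp.\ derivations) of $\wh L_I$ are extended to $\wh L$ by fixing (resp.\ killing) the remaining variables.

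The operators $\pa_i:\wh A\to\wh A$ are defined by $w=\epsilon(w)+\sum_i(\pa_iw)\,y_i$. They satisfy
\begin{equation}\label{Leibniz}
\pa_i(vw)=v\,\pa_iw+\epsilon(w)\,\pa_iv .
\end{equation}
Thus $\pa_i[v,w]=v\,\pa_iw-w\,\pa_iv$ for $v,w\in\wh L$, and induction on the degree gives
\begin{equation}\label{E-pa}
E_i(z)\,w=(\pa_iw)\cdot z\qquad\forall~z,w\in\wh L .
\end{equation}

We embed $F_n=\langle x_1,\dots,x_n\rangle$ in $\exp(\wh L)$ by $x_i\mapsto e^{y_i}$. Every $\phi\in\Aut(F_n)$ extends uniquely to $\wh\phi\in\Aut(\wh L)$. For a group $G$ with lower central series $G=\Gamma_1G\supset\Gamma_2G\supset\cdots$, put $\gr_kG=(\Gamma_kG/\Gamma_{k+1}G)\otimes\bbQ$. The $k$-th Johnson homomorphism $\theta_k:\gr_k\IA_n\to\md_k$ sends the class of $\phi$ to the degree $k$ term of $\log\wh\phi$. We quote three facts.

\begin{enumerate}
\item[\textbf{F1}] The group $\IA_n$ is finitely generated (Magnus). The map $\theta_1$ is an isomorphism (Cohen--Pakianathan, Farb, Kawazumi \cite{Kawazumi}), and $\theta_2$ is injective \cite{Pettet}.

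\item[\textbf{F2}] By \emph{generators} of $\Aut(F_n)$ we mean the Nielsen automorphisms $x_i\mapsto x_ix_l^{\pm1}$ and $x_i\mapsto x_l^{\pm1}x_i$, with index set $\{i,l\}$, and the inversion of $x_1$, with index set $\{1\}$. For $n\ge3$, there is a presentation on these generators in which every relator either involves at most three indices, or is the commutator of two Nielsen automorphisms with disjoint index sets. One takes Gersten's presentation \cite{Gersten} of the special automorphism group and adjoins the inversion.

\item[\textbf{F3}] Let $G$ be finitely generated, and let $\mh$ be a graded Lie algebra generated in degree $1$. A homomorphism $\rho:G\to\exp(\wh\mh)$ which induces an isomorphism $\gr G\to\mh$ is the Malcev completion of $G$. In this case $\rho(g)\in\exp(\wh\mh_{\ge k})$ if and only if a positive power of $g$ lies in $\Gamma_kG$. See \cite[Appendix A]{Quillen}.
\end{enumerate}

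\section{The recursive construction of the Malcev completion}\label{sec:constr}

\subsection{Jacobians and sprouts}

Let
$$
C:=\wh A\big/\big(\bbK+\wh L+\overline{[\wh A,\wh A]}\big)=\prod_{k\ge2}C_k ,
$$
and let $|w|$ be the class of $w\in\wh A$. The cyclic words of length $k$ form a basis of $C_k$. Those in the variables indexed by $I$ span a closed subspace $C_I\subset C$. Automorphisms and derivations of $\wh L$ act on $C$.

For an invertible matrix $M$ over $\wh A$ with constant term $M_0$, put
$$
\ell(M):=\big|\tr\log(M_0^{-1}M)\big| .
$$
The trace of a commutator of matrices has zero class in $C$. Hence the Campbell--Hausdorff formula gives $\ell(MN)=\ell(M)+\ell(N)$. If $M$ differs from the identity matrix only in the $i$-th row, then
\begin{equation}\label{one-row}
\ell(M)=\big|\log\big(M_{ii}/\epsilon(M_{ii})\big)\big| .
\end{equation}

For $\gamma\in\Aut(\wh L)$, let $\sJ(\gamma)$ be the matrix with entries $\sJ(\gamma)_{il}=\pa_l\,\gamma(y_i)$. For $\tau\in C$ and $D\in\wh\md_{\ge1}$, we set
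$$
\jac(\gamma):=\ell(\sJ(\gamma)),\qquad \gamma*\tau:=\jac(\gamma)+\gamma(\tau),\qquad \dv D:=\sum_i|\pa_iD(y_i)| .
$$
Note that $\jac$ vanishes on $\GL(H)$ and maps $\Aut(\wh L_I)$ to $C_I$. Also, $\dv\md_1=0$ and $\dv\md_k\subset C_k$ for $k\ge2$. Finally, put
$$
s(t):=\frac{e^t-1}{t},\qquad \sigma_I:=\sum_{i\in I}|\log s(y_i)|,\qquad \sigma:=\sigma_{[n]} .
$$
One may think of $\sigma$ as the logarithm of the density of the Haar measure in exponential coordinates.

\begin{prop}\label{prop:jac}
The operation $*$ is an action of $\Aut(\wh L)$ on $C$. For $D\in\wh\md_{\ge1}$ we have
\begin{equation}\label{exp-acts}
e^D*\tau=\tau+\frac{e^D-1}{D}\,(\dv D+D\tau).
\end{equation}
Moreover, $\wh\phi*\sigma=\sigma$ for every $\phi\in\Aut(F_n)$.
\end{prop}

\begin{proof}
Applying $\gamma$ to $\delta(y_i)=\sum_l\sJ(\delta)_{il}\,y_l$, we get $\sJ(\gamma\delta)=\gamma(\sJ(\delta))\,\sJ(\gamma)$. Hence
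$$
\jac(\gamma\delta)=\jac(\gamma)+\gamma\jac(\delta),
$$
which says that $*$ is an action.

The homogeneous components of $\jac(e^{tD})$ are polynomial in $t$, and the derivative at $t=0$ is $\dv D$. By the last identity, the derivative at any $t$ is $e^{tD}\dv D$. Integration gives \eqref{exp-acts}.

It suffices to check the last assertion for a generator $\phi$. Write $\phi(x_i)-1=\sum_lM_{il}\,(x_l-1)$, where $M$ is the matrix of Fox derivatives. It differs from the identity in one row, and the diagonal entry of that row is $1$, $x_l^{\pm1}$ or $-x_1^{-1}$. So $\ell(M)=0$ by \eqref{one-row}. Let $S$ be the diagonal matrix with entries $s(y_i)$. Since $x_i-1=s(y_i)y_i$, we have $\wh\phi(S)\,\sJ(\wh\phi)=MS$. Applying $\ell$ gives $\wh\phi(\sigma)+\jac(\wh\phi)=\sigma$.
\end{proof}

\begin{defi}
We write $\tau\sim\tau'$ if $\tau$ and $\tau'$ lie in one orbit of the action $*$, and we call $\tau$ \emph{trivial} if $\tau\sim0$. An \emph{$N$-th sprout} for $\tau$ is an element $\alpha\in\cU$ such that $\alpha*\tau$ vanishes in degrees $\le N$.
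\end{defi}

Since $\GL(H)$ fixes $0$, the trivial classes are exactly the classes $\jac(\gamma)$ with $\gamma\in\cU$. The identity is a first sprout for every $\tau$.

\begin{example}\label{ex:missing}
If $I\ne[n]$, then every $\tau\in C_I$ is trivial. Indeed, choose $l\notin I$ and $g\in\wh A_I$ with $\epsilon(g)=0$ and $|g|=\tau$. The automorphism $\gamma:y_l\mapsto e^g\cdot y_l$ has $\pa_l\gamma(y_l)=e^g$. So $\jac(\gamma)=\tau$ by \eqref{one-row}.
\end{example}

This example does not apply to $\sigma$, which involves all the variables. In fact, for $n=1$ the group $\cU$ is trivial and $\sigma$ has no second sprout.

The next proposition is our form of the correction argument from \cite{DS}.

\begin{prop}\label{prop:strip}
Let $\gamma\in\cU_I$ and $k\geq2$. If $\jac(\gamma)$ vanishes in degrees $<k$, then its term of degree $k$ is the divergence of a degree $k$ derivation of $L_I$. If $\jac(\gamma)=0$, then $\gamma=\cdots e^{D_3}e^{D_2}e^{D_1}$, where $D_i$ is a degree $i$ derivation of $L_I$ with $\dv D_i=0$.
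\end{prop}

\begin{proof}
Suppose that $\log\gamma$ has no terms of degree $<i$, and let $D_i$ be its term of degree $i$. By \eqref{exp-acts}, the degree $i$ term of $\jac(\gamma)$ is $\dv D_i$. If it vanishes, then $\jac(e^{-D_i})=0$, again by \eqref{exp-acts}. So $\gamma e^{-D_i}$ has the same Jacobian as $\gamma$, and its logarithm has no terms of degree $\le i$. Repeating this for $i=1,\dots,k-1$ proves the first assertion. Repeating it for all $i$ proves the second.
\end{proof}

\begin{prop}\label{prop:recursion}
\textup{(a)} Let $\tau$ be defined over $\bbQ$ and trivial over $\bbR$. For every rational $N$-th sprout $\alpha$ for $\tau$, the finite dimensional linear system
\begin{equation}\label{system}
\dv D=(\alpha*\tau)_{N+1},\qquad D\in\md_{N+1},
\end{equation}
has a rational solution, and $e^{-D}\alpha$ is an $(N+1)$-th sprout. In particular, $\tau$ is trivial over $\bbQ$.

\textup{(b)} Let $\tau(t)$, $t\in\bbR$, be a family of real classes whose homogeneous components are polynomial in $t$. If $\tau(t)$ is trivial for all $t\ne0$, then so is $\tau(0)$.
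\end{prop}

\begin{proof}
(a) The class $\alpha*\tau$ is trivial over $\bbR$ and vanishes in degrees $\le N$. By Proposition \ref{prop:strip}, the system \eqref{system} has a real solution. Its coefficients are rational, so it has a rational solution. By \eqref{exp-acts}, the class $e^{-D}*(\alpha*\tau)$ vanishes in degrees $\le N+1$. Starting from the identity, we get a sequence of sprouts which converges in $\cU$, and its limit sends $\tau$ to $0$.

(b) We construct $N$-th sprouts $\alpha_N(t)$ for $\tau(t)$ which are polynomial in $t$ in each degree, starting from $\alpha_1(t)=1$. Given $\alpha_N(t)$, let $c(t)$ be the degree $N+1$ term of $\alpha_N(t)*\tau(t)$. It is a polynomial in $t$. By Proposition \ref{prop:strip}, its values at all $t\ne0$ lie in the subspace $\dv\md_{N+1}$. Hence so do its coefficients, and $c(t)=\dv D(t)$ for a polynomial $D(t)$ with coefficients in $\md_{N+1}$. Put $\alpha_{N+1}(t)=e^{-D(t)}\alpha_N(t)$. The limit of the elements $\alpha_N(0)$ sends $\tau(0)$ to $0$.
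\end{proof}

\subsection{The main theorem}

Let $W:=\md_1\cong H^*\otimes\Lambda^2H$, and let $R$ be the kernel of the bracket $\Lambda^2W\to\md_2$. We define the quadratic Lie algebra
\begin{equation}\label{h}
\mh:=\mathrm{Lie}(W)\big/(R),
\end{equation}
with $W$ in degree $1$. The group $\GL(H)=\GL_n(\bbQ)$ acts on $\mh$. The identity map of $W$ extends to an equivariant homomorphism $\pi:\mh\to\md_{\ge1}$, which is injective in degrees $1$ and $2$. It induces a homomorphism of groups
$$
\Pi:\cE:=\GL(H)\ltimes\exp(\wh\mh)\longrightarrow\Aut(\wh L).
$$

\begin{thm}\label{thm:main}
Let $n\ge12$. There are an element $\alpha\in\cU$ and a homomorphism $\rho:\Aut(F_n)\to\cE$ such that
\begin{equation}\label{rho-lifts}
\Pi\rho(\phi)=\alpha\,\wh\phi\,\alpha^{-1}\qquad\forall~\phi\in\Aut(F_n),
\end{equation}
and the restriction $\rho:\IA_n\to\exp(\wh\mh)$ is the Malcev completion of $\IA_n$. Up to any given degree, $\alpha$ and the values of $\rho$ on the generators are found by solving finitely many finite dimensional linear systems over $\bbQ$.
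\end{thm}

\begin{cor}\label{cor:formal}
For $n\ge12$, the group $\IA_n$ is $1$-formal, and the graded Lie algebra $\gr\IA_n$ has the finite quadratic presentation \eqref{h}. \qed
\end{cor}

\begin{cor}\label{cor:outer}
For $n\ge12$, the image $\IO_n$ of $\IA_n$ in $\mathrm{Out}(F_n)$ is $1$-formal.
\end{cor}

The rational form of Andreadakis' conjecture fails in rank $3$ \cite{Bartholdi}. The next corollary shows that, in large ranks, any such failure disappears after three generators are added, in all degrees at once.

\begin{cor}\label{cor:Andr}
Let $n\ge12$ and $k\ge1$. If $\phi\in\IA_{n-3}$ acts trivially on $F_{n-3}/\Gamma_{k+1}F_{n-3}$, then a positive power of $\phi$ lies in $\Gamma_k\IA_n$.
\end{cor}

The theorem rests on two lemmas.

\begin{lem}\label{lem:Haar}
In any number $n\ge3$ of variables, the class $\sigma$ is trivial over $\bbR$.
\end{lem}

For $J\subset[n]$, let $W_J\subset W$ be the space of degree $1$ derivations of $L_J$. Let $\mh_J\subset\mh$ be the subalgebra generated by $W_J$, and put
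$$
\cE_J:=\GL(H_J)\ltimes\exp(\wh\mh_J)\subset\cE .
$$

\begin{lem}\label{lem:local}
\textup{(a)} If $J\ne[n]$, then $\pi$ is injective on $\mh_J$. Consequently, $\Pi$ is injective on $\cE_J$.

\textup{(b)} Let $I\subset J\subset[n]$, where $J\setminus I$ has at least two elements. Then every $\gamma\in\Aut(\wh L_I)$ with $\jac(\gamma)=0$ lies in $\Pi(\cE_J)$.
\end{lem}

\subsection{Deduction of Theorem \ref{thm:main} from Lemmas \ref{lem:Haar} and \ref{lem:local}}

Divide $[n]$ into four consecutive \emph{blocks} $B_1,B_2,B_3,B_4$ of sizes $n-9,3,3,3$. Each block has at least three elements.

\medskip\noindent\emph{Step 1: the change of coordinates.}
Apply Lemma \ref{lem:Haar} and Proposition \ref{prop:recursion}(a) to the variables of the block $B_r$. This gives a rational element $\alpha_r\in\cU_{B_r}$ with $\alpha_r*\sigma_{B_r}=0$. The $\alpha_r$ commute, and each of them fixes the variables of the other blocks. Hence $\alpha:=\alpha_1\alpha_2\alpha_3\alpha_4$ satisfies $\alpha*\sigma=0$.

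For $\phi\in\Aut(F_n)$, put $\phi':=\alpha\wh\phi\alpha^{-1}$. By Proposition \ref{prop:jac},
$$
\jac(\phi')=\phi'*0=\alpha*(\wh\phi*\sigma)=0 .
$$

\medskip\noindent\emph{Step 2: lifting the generators.}
Let $\phi$ be a generator, and let $I$ be the union of the one or two blocks which meet its index set. The elements $\alpha_r$ with $B_r\not\subset I$ commute with $\wh\phi$, so $\phi'\in\Aut(\wh L_I)$.

Let $T\subset[n]\setminus I$ have two elements. By Lemma \ref{lem:local}, $\phi'$ has a unique preimage in $\cE_{I\cup T}$. If $T'$ is another such set, both preimages lie in $\cE_{I\cup T\cup T'}$. Since $[n]\setminus I$ has at least six elements, $I\cup T\cup T'\ne[n]$, so the two preimages coincide. We call their common value $\rho(\phi)$. Each homogeneous component of its logarithm is found by solving a linear system with matrix $\pi$.

\medskip\noindent\emph{Step 3: the relations.}
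Let $J$ be a union of three blocks. For a generator $\phi$ with index set in $J$, we may choose $T\subset J$, so that $\rho(\phi)\in\cE_J$. The map $\Pi$ is injective on $\cE_J$, and $\phi\mapsto\phi'$ is a homomorphism. Therefore:
\begin{quote}
$(\star)$ every relation between generators whose indices lie in three blocks holds for their lifts.
\end{quote}
By \textbf{F2}, it remains to show that $\rho(\phi)$ commutes with $\rho(\psi)$ when $\phi$ and $\psi$ are Nielsen automorphisms whose index sets $\{i,l\}$ and $\{i',l'\}$ meet all four blocks.

Choose $m\ne i'$ in the block of $i'$. In $\Aut(F_n)$, the element $\phi$ is a commutator of Nielsen automorphisms with index sets $\{i,m\}$ and $\{m,l\}$. This relation involves three blocks. Each of these Nielsen automorphisms commutes with $\psi$, and each such relation also involves three blocks. So $(\star)$ shows that $\rho(\phi)$ commutes with $\rho(\psi)$.

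Thus $\rho$ extends to a homomorphism. Equation \eqref{rho-lifts} holds because it holds for the generators.

\medskip\noindent\emph{Step 4: the Malcev completion.}
By \eqref{rho-lifts}, $\rho$ maps $\IA_n$ to $\exp(\wh\mh)$. So it induces a homomorphism of graded Lie algebras $\gr\rho:\gr\IA_n\to\mh$. Conjugation by $\alpha\in\cU$ does not change the leading term of $\log\wh\phi$. Hence $\pi\circ\gr_k\rho=\theta_k$.

By \textbf{F1}, the map $\gr\rho$ is bijective in degree $1$ and injective in degree $2$. Therefore the relations $R$ hold in $\gr\IA_n$, and $\theta_1^{-1}$ extends to a homomorphism $\mh\to\gr\IA_n$. Both Lie algebras are generated in degree $1$, so this homomorphism is inverse to $\gr\rho$. Now \textbf{F3} completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor:Andr}]
Let $J=B_1\cup B_2\cup B_3=[n-3]$. By Step 3, $\rho(\phi)\in\cE_J$. The assumption on $\phi$ means that $\log\wh\phi\in\wh\md_{\ge k}$, so $\log\phi'\in\wh\md_{\ge k}$. The graded map $\pi$ is injective on $\mh_J$, hence $\rho(\phi)\in\exp(\wh\mh_{\ge k})$. It remains to apply \textbf{F3}.
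\end{proof}

\section{The proof of Lemma \ref{lem:Haar}}\label{sec:Haar}

In this section $\bbK=\bbR$. Our input is the solution of the Kashiwara--Vergne problem by A.~Alekseev and E.~Meinrenken \cite{AM}, in the form given by A.~Alekseev and C.~Torossian \cite{AT}.

\begin{thm}[\cite{AM}, \cite{AT}]\label{thm:KV}
There are Lie series $a,b$ in two variables $p,q$ and a series $f\in t^2\bbR[[t]]$ such that the derivation $u$ given by $u(p)=[p,a]$, $u(q)=[q,b]$ satisfies
\begin{gather*}
e^u(p+q)=\log(e^pe^q),\qquad
\jac(e^u)=\big|f(p)+f(q)-f(\log(e^pe^q))\big| ,
\end{gather*}
and such that $f(t)+f(-t)=\log s(t)-t/2$.
\end{thm}

The last equation is the formula for the even part of the Duflo function \cite[Section 6]{AT}. To compare conventions, note that
\begin{equation}\label{div-u}
\dv u=|p\,\pa_pa+q\,\pa_qb| .
\end{equation}
This is the divergence of \cite{AT} with its linear term discarded. By \eqref{exp-acts}, $\jac(e^u)$ is then the Jacobian cocycle of \cite{AT} with its linear term discarded.

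Adding a multiple of $p$ to $a$ does not change $u$. So we may assume that
\begin{equation}\label{normal}
\text{the linear part of $b-a$ vanishes for $q=-p$.}
\end{equation}

\subsection{Two consequences of Theorem \ref{thm:KV}}

Given $P,Q\in\wh L$, let $\iota$ be the substitution $p\mapsto P$, $q\mapsto Q$. We put $\bar a=\iota(a)$, $a_p=\iota(\pa_pa)$, $a_q=\iota(\pa_qa)$, and similarly for $b$. Thus
\begin{equation}\label{chain}
\bar a=a_pP+a_qQ,\qquad \bar b=b_pP+b_qQ .
\end{equation}

\begin{claim}\label{cl:transport}
Suppose that $\eta\in C$ and $v\in\wh\md_{\ge1}$ satisfy
$$
v(P)=[P,\bar a],\qquad v(Q)=[Q,\bar b],\qquad \dv v+v\eta=|a_pP+b_qQ| .
$$
Then $e^v*\big(\eta+|f(P+Q)|\big)=\eta+|f(P)|+|f(Q)|$.
\end{claim}

\begin{proof}
The first two conditions give $v\iota=\iota u$. By \eqref{div-u}, the third says that $\dv v+v\eta=\iota(\dv u)$. So \eqref{exp-acts} gives $e^v*\eta=\eta+\iota\jac(e^u)$. Moreover, $e^v|f(P+Q)|=\iota|f(\log(e^pe^q))|$. Add these two equations and use Theorem \ref{thm:KV}.
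\end{proof}

\begin{claim}\label{cl:merge}
Let $[n]=I\sqcup I'\sqcup I''$, where $I''$ may be empty. Let $P\in\wh L_I$, $Q\in\wh L_{I'}$ and $\eta\in C_I+C_{I'}+C_{I''}$. Then
$$
\eta+|f(P)|+|f(Q)|\ \sim\ \eta+|f(P+Q)| .
$$
\end{claim}

\begin{proof}
Put $v(y_i)=[y_i,\bar a]$ for $i\in I$, $v(y_i)=[y_i,\bar b]$ for $i\in I'$, and $v(y_i)=0$ for $i\in I''$. Then $v(w)=[w,\bar a]$ for all $w\in\wh A_I$, and $v(w)=[w,\bar b]$ for all $w\in\wh A_{I'}$. This gives the first two conditions of Claim \ref{cl:transport}, and also $v\eta=0$.

For $i\in I$, equation \eqref{chain} gives $\pa_i\bar a=a_p\,\pa_iP$. Since $|\bar a|=0$, we get
$$
\sum_{i\in I}|\pa_i[y_i,\bar a]|=\sum_{i\in I}|a_p\,(\pa_iP)\,y_i|=|a_pP| .
$$
In the same way, the indices in $I'$ contribute $|b_qQ|$ to $\dv v$. So Claim \ref{cl:transport} applies.
\end{proof}

\begin{claim}\label{cl:handle}
In two variables $x,y$, we have
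$$
|\log s(x)|+|\log s(y)|\ \sim\ |f([x,y])| .
$$
\end{claim}

\begin{proof}
Put $P=e^xye^{-x}$, $Q=-y$ and $\eta=|\log s(x)|$. Define a derivation $v$ by
$$
v(x)=s(x)^{-1}\cdot(e^x\bar b\,e^{-x}-\bar a),\qquad v(y)=[y,\bar b].
$$
By \eqref{normal}, $v\in\wh\md_{\ge1}$. The formula for the derivative of the exponential gives $v(e^x)e^{-x}=s(x)\cdot v(x)$, so
$$
v(e^x)=e^x\bar b-\bar a\,e^x .
$$
It follows that
$$
v(P)=[e^x\bar b\,e^{-x}-\bar a,\,P]+[P,\,e^x\bar b\,e^{-x}]=[P,\bar a],\qquad v(Q)=[Q,\bar b].
$$

To compute the divergence, put $\pa'w:=(\pa_xw)\,s(x)^{-1}$. This operator obeys the rule \eqref{Leibniz}. From $e^x=1+s(x)x$ we get $\pa_x\,v(e^x)=v(s(x))+s(x)\,\pa_xv(x)$. Hence $|\pa'v(e^x)|=v\eta+|\pa_xv(x)|$, that is,
$$
\dv v+v\eta=|\pa'v(e^x)|+|\pa_yv(y)| .
$$
We have $\pa'e^x=1$ and $\pa'e^{-x}=-e^{-x}$. Therefore
$$
\pa'P=-P,\qquad \pa_yP=e^x,\qquad \pa'Q=0,\qquad \pa_yQ=-1 .
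$$
By \eqref{chain}, $\pa'\bar a=-a_pP$, $\pa'\bar b=-b_pP$ and $\pa_y\bar b=b_pe^x-b_q$. Since $|\bar a|=|\bar b|=0$, we obtain
\begin{align*}
\dv v+v\eta&=|e^x\pa'\bar b-\pa'\bar a+y\,\pa_y\bar b|\\
&=|-e^xb_pP+a_pP+y\,b_pe^x-y\,b_q|\ =\ |a_pP+b_qQ| .
\end{align*}
In the last step, the first and third terms cancel because $Pe^x=e^xy$.

Now $|f(P)|+|f(Q)|=|f(y)+f(-y)|=|\log s(y)|$. So Claim \ref{cl:transport} gives
$$
|\log s(x)|+|\log s(y)|\ \sim\ \eta+|f(P+Q)| .
$$
Finally, let $\delta$ be the automorphism $x\mapsto x$, $y\mapsto s(x)\cdot y$. Then $\jac(\delta)=\eta$ by \eqref{one-row}, and $\delta([x,y])=(e^x-1)\cdot y=P+Q$. Hence $\eta+|f(P+Q)|=\delta*|f([x,y])|$.
\end{proof}

\subsection{The degeneration argument}

First let $n=3$, and call the variables $x,y,z$. The automorphisms used in Claim \ref{cl:handle} fix $z$, so
$$
\sigma\ \sim\ |f([x,y])|+|f(z)|+|f(-z)| .
$$
Claim \ref{cl:merge}, with $P=[x,y]$, $Q=z$ and $\eta=|f(-z)|$, then shows that $\sigma\sim\tau(0)$, where
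$$
\tau(t):=\big|f(tx+[x,y]+z)\big|+|f(-z)| .
$$
The homogeneous components of $\tau(t)$ are polynomial in $t$.

Let $t\ne0$. The substitution $\gamma:x\mapsto tx+[x,y]+z$, which fixes $y$ and $z$, is an automorphism. We have $\pa_x\gamma(x)=t-y$. So by \eqref{one-row},
$$
\jac(\gamma)=\eta_t:=|\log(1-y/t)| .
$$
This class involves only $y$, so it is fixed by $\gamma$. Therefore
$$
\tau(t)=\gamma*\big(|f(x)|+|f(-z)|-\eta_t\big).
$$
We apply Claim \ref{cl:merge} again, now with $P=x$, $Q=-z$ and $\eta=-\eta_t$. Then we apply the linear substitution $x\mapsto x+z$. This gives
$$
\tau(t)\ \sim\ |f(x-z)|-\eta_t\ \sim\ |f(x)|-\eta_t .
$$
The last class does not involve $z$, so it is trivial by Example \ref{ex:missing}.

Thus $\tau(t)$ is trivial for all $t\ne0$. By Proposition \ref{prop:recursion}(b), $\tau(0)$ is trivial, and hence so is $\sigma$.

Now let $n>3$. By the case just treated, an automorphism of $\wh L_{\{1,2,3\}}$ carries $\sigma$ to $\sigma_{\{4,\dots,n\}}$. This class is trivial by Example \ref{ex:missing}. \qed

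\section{The proof of Lemma \ref{lem:local}}\label{sec:local}

\subsection{Injectivity}

The proof of part (a) is modeled on the proof that $K_2$ is central in the Steinberg group \cite[Section 5]{Milnor}.

Let $\mg:=\md_0\ltimes\mh$, where $\md_0=\mathfrak{gl}(H)$, and extend $\pi$ to $\mg\to\md$ by the identity of $\md_0$. This map is injective in degrees $\le2$. So an identity in $\mg$ of degree $\le2$ may be verified in $\md$.

Fix $l\notin J$. Let $c:L_J\to\mh$ be the Lie homomorphism defined on generators by
$$
c(y)=-E_l([y,y_l])\in W,\qquad y\in H_J .
$$
Then $\pi c(w)=-E_l([w,y_l])$ for all $w\in L_J$, since the right hand side is also a Lie homomorphism in $w$. For $D\in W_J$, $y\in H_J$ and $i\in J$, the following identities hold in $\mg$:
\begin{align}
[D,c(y)]&=c(Dy),\label{id1}\\
[c(y),E_i(y_l)]&=-E_i([y,y_l]),\label{id2}\\
[D,E_i(y_l)]&=\sum_{m\in J}\big[c(\pa_iD(y_m)),\,E_m(y_l)\big].\label{id3}
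\end{align}
Each has degree $\le2$, so it suffices to evaluate both sides on the generators of $L$. In \eqref{id2}, the value of the left hand side on $y_l$ is a multiple of $[y_l,y_l]=0$. In \eqref{id3}, we have $\pa_iD(y_m)\in H_J$. By \eqref{E-pa} and \eqref{id2}, both sides equal $-\sum_mE_m([\pa_iD(y_m),y_l])$.

Let $N\subset\mg$ be the span of the elements
\begin{equation}\label{span}
\ad c(y_{i_1})\cdots\ad c(y_{i_r})\,E_i(y_l),\qquad r\ge0,\quad i,i_1,\dots,i_r\in J .
\end{equation}

\begin{claim}\label{cl:N}
We have $[\mh_J,N]\subset N$, and $\pi$ is injective on $N$.
\end{claim}

\begin{proof}
The space $N$ is stable under $\ad c(H_J)$, and hence under $\ad c(L_J)$. Let $D\in W_J$. We show by induction on $r$ that $\ad D$ maps the element \eqref{span} into $N$. For $r=0$ this is \eqref{id3}. The inductive step follows from \eqref{id1}, which gives
$$
[D,[c(y),X]]=[c(Dy),X]+[c(y),[D,X]] .
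$$
Since $W_J$ generates $\mh_J$, the first assertion follows.

The derivation $\pi c(y)$ kills $H_J$. It sends $w\cdot y_l$ to $-(wy)\cdot y_l$ for $w\in A_J$. So the image of \eqref{span} under $\pi$ sends
$$
y_i\mapsto(-1)^r\,(y_{i_r}\cdots y_{i_1})\cdot y_l
$$
and kills every $y_m$ with $m\in J\setminus\{i\}$. Since $\pa_l(w\cdot y_l)=w$ for $w\in A_J$, these images are linearly independent.
\end{proof}

Suppose that $\mh_J\cap\ker\pi\ne0$. This space is graded and stable under the diagonal matrices. So it contains a nonzero weight vector $\kappa$ of some degree $k\ge1$, with $[E_i(y_i),\kappa]=\nu_i\kappa$. We have $\nu_i=0$ for $i\notin J$, and $\sum_i\nu_i=k$.

Let $i\in J$. By Claim \ref{cl:N},
$$
[\kappa,E_i(y_l)]\in N\cap\ker\pi=0 .
$$
The elements $E_i(y_l)$, $E_l(y_l)-E_i(y_i)$ and $E_l(y_i)$ form an $\mathfrak{sl}_2$-triple acting on the finite dimensional space $\mh_k$. The vector $\kappa$ is killed by the raising operator $E_i(y_l)$. So its weight $\nu_l-\nu_i=-\nu_i$ is nonnegative.

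Thus $\nu_i\le0$ for all $i$, which contradicts $\sum_i\nu_i=k\ge1$. Part (a) is proved.

\subsection{Lifting automorphisms with trivial Jacobian}

The computation below is of the kind used in \cite{Darne} and \cite{Satoh}. We need the fact that two spare variables suffice in every degree.

\begin{claim}\label{cl:spare}
Let $l,m\in J\setminus I$ be distinct. Every homogeneous derivation $D$ of $L_I$ of degree $k\ge1$ with $\dv D=0$ lies in $\mm:=\pi(\mh_J)$.
\end{claim}

\begin{proof}
For $k=1$ we have $D\in W_J$, so let $k\ge2$. The subalgebra $\mm$ is normalized by $\mathfrak{gl}(H_J)$. For $r\in J$, $w\in L_{J\setminus\{r\}}$ and $y\in H_{J\setminus\{r\}}$, we have
$$
\big[E_r(w),E_r([y,y_r])\big]=E_r([y,w]).
$$
By induction on the degree, $\mm$ therefore contains $E_r(w)$ for every $w\in L_{J\setminus\{r\}}$ of degree $\ge2$.

Write $D=\sum_{i\in I}E_i(w_i)$ and put $g=\sum_{i\in I}\pa_iw_i\in A_I$. By \eqref{E-pa},
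$$
\sum_{i\in I}\big[E_l(w_i),E_i(y_l)\big]=D-E_l(g\cdot y_l).
$$
The left hand side lies in $\mm$, so it remains to show that $E_l(g\cdot y_l)\in\mm$.

Since $|g|=\dv D=0$, the element $g$ is a sum of commutators $[g',g'']$ of homogeneous elements of $A_I$ of positive degree. For homogeneous $v,v'\in A_I$ with $\deg v>0$, the space $\mm$ contains
$$
X(v,v'):=\big[E_l(v\cdot y_m),E_m(v'\cdot y_l)\big]=E_m(v'v\cdot y_m)-E_l(vv'\cdot y_l).
$$
Hence it contains $X(g'',g')-X(g'g'',1)=E_l([g',g'']\cdot y_l)$.
\end{proof}

Now let $\gamma\in\Aut(\wh L_I)$ satisfy $\jac(\gamma)=0$. Write $\gamma=\gamma_1\gamma_0$ with $\gamma_1\in\cU_I$ and $\gamma_0\in\GL(H_I)$. Then $\jac(\gamma_1)=0$. By Proposition \ref{prop:strip}, $\gamma_1=\cdots e^{D_2}e^{D_1}$, where $D_k$ is a degree $k$ derivation of $L_I$ with zero divergence. By Claim \ref{cl:spare}, $D_k=\pi(z_k)$ for some $z_k\in\mh_J$ of degree $k$. The product $(\cdots e^{z_2}e^{z_1})\gamma_0$ converges in $\cE_J$, and $\Pi$ maps it to $\gamma$. This proves part (b). \qed

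\appendix

\section{Outer automorphisms}\label{app:outer}

Here we prove Corollary \ref{cor:outer}. Let $\mk:=\ker(\pi:\mh\to\md)$, which is concentrated in degrees $\ge3$. Let $\mi\subset\mh$ be the image of the Lie homomorphism $\beta:L\to\mh$ given by $\beta(y)=\ad y\in W$ for $y\in H$. Since $\pi\beta=\ad$ is injective, $\pi$ maps $\mi$ isomorphically onto $\ad L$. In particular, $\mi\cap\mk=0$.

For $D\in W$ and $y\in H$, the identity $[D,\beta(y)]=\beta(Dy)$ has degree $2$ and holds in $\md$. So it holds in $\mh$. Hence $\mi$ is an ideal generated in degree $1$, and $[\mh,\mi]\subset[\mi,\mi]$. The quotient $\mh/\mi$ is a quadratic Lie algebra.

Let $\phi_i\in\IA_n$ be the conjugation by $x_i$, and let $\mn\subset\wh\mh$ be the closed subalgebra generated by the elements $\log\rho(\phi_i)$. The inner automorphisms form a normal subgroup, and Malcev completion is right exact. So Theorem \ref{thm:main} shows that $\mn$ is an ideal and that $\wh\mh/\mn$ is the Malcev Lie algebra of $\IO_n$.

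By \eqref{rho-lifts}, $\pi\log\rho(\phi_i)=\ad\alpha(y_i)$. The elements $\alpha(y_i)$ freely generate $\wh L$, so $\pi$ maps $\mn$ isomorphically onto $\ad\wh L$. Therefore $\mn$ is the graph of a continuous linear map $\lambda:\wh\mi\to\wh\mk$.

Since $\wh\mi$, $\wh\mk$ and $\mn$ are ideals, we have
$$
\lambda([z,w])=[z,\lambda(w)]\qquad\forall~z\in\wh\mh,\ w\in\wh\mi .
$$
For $z\in\wh\mi$, the right hand side lies in $\wh\mi\cap\wh\mk=0$. So $\lambda$ vanishes in degrees $\ge2$. The same identity then shows that the image of $\lambda$ is central in $\wh\mh$.

Let $\Lambda$ be the composition of the projection $\wh\mh\to W$, a linear retraction $W\to\mi_1$, and $\lambda$. It kills all brackets and takes central values of degree $\ge3$. Hence $1+\Lambda$ is an automorphism of $\wh\mh$, and it carries $\wh\mi$ onto $\mn$. Thus $\wh\mh/\mn$ is isomorphic to the completion of $\mh/\mi$. \qed

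\end{document}
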